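\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\HH{\mathbb H}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Ent{\mathsf H}
\def\eps{\varepsilon}
\DeclareMathOperator{\mse}{mse}

\begin{document}
\title{On the Bogomolny--Schmit Law for Random Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of nodal domains of individual eigenfunctions is determined asymptotically on a family of random closed hyperbolic surfaces of large genus. It follows the random wave prediction. The main step is that these eigenfunctions, suitably normalized, converge locally to a nonzero Gaussian wave.
\end{abstract}
\maketitle

\section{Introduction}

By Pleijel's theorem \cite{Pl}, the number $N$ of nodal domains of the $n$-th eigenfunction of a membrane satisfies $\limsup N/n\le 0.691\ldots$. Bourgain \cite{B1} lowered this constant slightly, motivated by the much smaller value expected on chaotic surfaces. There, according to \cite{BGS,BoS}, one should have
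\be\label{law}
N/n\to c_0,\qquad c_0=4\pi\nu_0,
\ee
where $\nu_0$ is the number of nodal domains per unit area of the Gaussian plane wave of frequency one. The existence and positivity of $\nu_0$ are due to Nazarov and Sodin \cite{NS}. The percolation model of \cite{BoS} suggests $c_0\approx0.0624$, and simulations give about $0.0589$ \cite{BK}.

We prove \eqref{law} for individual eigenfunctions of random hyperbolic surfaces, when first the genus and then the eigenvalue tend to infinity.

The surfaces are as follows. Let $m$ be a multiple of $6$. Take $m/3$ ideal triangles, pair their $m$ sides uniformly at random, and glue them without shear, respecting orientations. This is the cusped surface $M_0^O$ of Brooks and Makover \cite{BM}. Fix $\Sigma=(\mathbb Z/2\mathbb Z)^b$ and attach independent uniform elements of $\Sigma$ to the glued pairs. They define a $\Sigma$-cover $M^O$ of $M_0^O$. Let $M$ be its conformal compactification. With probability tending to one, $M$ is connected and of large genus. We give it the hyperbolic metric, so that $\Sigma$ acts by isometries. A real eigenfunction $\psi\ne0$ on $M$ is called \emph{new} if it transforms under $\Sigma$ by a character $\chi\ne1$. For $b=1$ these are the odd eigenfunctions on a random double cover.

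Denote by $\psi^*$ the lift of $\psi$ to the hyperbolic plane $\HH$, based at a uniformly random unit tangent vector of $M$. For $\lambda>\frac14$, let $\Psi_\lambda$ be the centered Gaussian eigenfunction on $\HH$ whose covariance is the spherical function of eigenvalue $\lambda$. Let $D$ be its nodal domain containing a fixed point, and put
$$
\nu(\lambda)=\E\,\frac1{|D|},\qquad \mu(\lambda)=\frac1{4\pi}\int_{1/4}^\lambda\tanh\Big(\pi\sqrt{u-\tfrac14}\Big)\,du .
$$
Fix a metric for weak convergence of probability laws on $C^1_{\rm loc}(\HH)$.

\bigskip
\noindent{\bf Proposition.} {\it Fix $b\ge1$, $\frac14<\lambda_-<\lambda_+<\infty$ and $\eps>0$. With probability tending to one as $m\to\infty$, every new eigenfunction $\psi$ on $M$ with eigenvalue $\lambda=\lambda_n(M)\in[\lambda_-,\lambda_+]$ has the following properties.
\begin{itemize}
\item[(i)] The law of some constant multiple of $\psi^*$ is within $\eps$ of the law of $\Psi_\lambda$.
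\item[(ii)] The number $N$ of nodal domains of $\psi$ satisfies
$$
\Big|\frac N{|M|}-\nu(\lambda)\Big|<\eps,\qquad \Big|\frac Nn-\frac{\nu(\lambda)}{\mu(\lambda)}\Big|<\eps .
$$
\end{itemize}
New eigenfunctions account for a proportion $1-2^{-b}+o(1)$ of the spectrum in $[\lambda_-,\lambda_+]$. Moreover $\nu(\lambda)>0$, and $\nu(\lambda)/\mu(\lambda)\to c_0$ as $\lambda\to\infty$.}
\bigskip

Letting $b$, $\lambda_-$ and $\lambda_+/\lambda_-$ grow slowly, we obtain closed hyperbolic surfaces on which \eqref{law} holds for a proportion $1-o(1)$ of an orthonormal eigenbasis below $\lambda_+\to\infty$. We prove nothing about a fixed surface, or about the numerical value of $c_0$.

Statement (i) is a version of the conjecture of Abert, Bergeron and Le Masson \cite{ABL}, with the $L^2$ normalization replaced by another one. Its model is the theorem of Backhausz and Szegedy \cite{BSz}, extended in \cite{DM}: the $\ell^2$-normalized eigenvectors of random regular graphs are locally Gaussian, with a variance that may be zero. At the spectral edge the variance is one \cite{HHY}, and lower bounds for nodal counts on these graphs appear in \cite{GMMS}. The passage from local Gaussian behavior to nodal counts goes back to work on flat tori \cite{B2,BW}; see also \cite{In}. We know of no earlier asymptotic formula for $N$ on random hyperbolic surfaces.

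A limit equal to zero says nothing about nodal domains. We therefore normalize $\psi$ by a small fractional moment. Dong's inequality \cite{Do} and the spectral gap then give a nonzero local limit $X$, but its variance may be infinite. We identify $X$ by means of two ingredients.

The first is that any ergodic random eigenfunction is the sum of a Gaussian wave and a part $X_0$ which can be recovered exactly after the addition of an arbitrarily large Gaussian wave (Lemma \ref{structure}). The second is an entropy inequality, in the spirit of \cite{Bow,BSz}. It says that refining a noisy observation of the boundary value of $X_0$ hardly improves our knowledge of certain linear functionals of $X_0$ (Lemma \ref{entropy}). So a coarse and very noisy observation already determines $X_0$. Such an observation sees only the cusps, and different cusps turn out to be almost independent. This forces $X_0$ to be deterministic, hence zero by symmetry.

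Section 2 contains these tools, and Section 3 assembles them.

\section{Preliminaries}

Let $G=PSL_2(\R)$ and $\Gamma=PSL_2(\mathbb Z)$. The latter is the free product of the groups generated by $\iota(x)=-1/x$ and $R(x)=-1/(x+1)$, of orders $2$ and $3$. It acts simply transitively on the oriented edges, or \emph{darts}, of the Farey tessellation. Let $e$ be the dart from $0$ to $\infty$, and attach to $\gamma e$ the boundary arc $\gamma(0,\infty)$. The reverse of $e$ is $\bar e=\iota e$. The \emph{children} $e',e''$ of $e$ are its images under $x\mapsto x+1$ and $x\mapsto x/(x+1)$, with arcs $(1,\infty)$ and $(0,1)$. These notions are transported by $\Gamma$. The darts $e,Re,R^2e$ bound a triangle, and the children of $\bar e$ are $\bar e'=Re$ and $\bar e''=R^2e$.

The set $\Omega$ of darts of $M^O$ carries a right action of $\Gamma$ and a commuting free action of $\Sigma$, with $|\Omega/\Sigma|=m$. For $d\in\Omega$, let $p_d:\HH\to M^O$ be the covering that takes $e$ to $d$, so that $p_{d\gamma}=p_d\circ\gamma$.

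We write $\Ent$ for Shannon entropy. If $\mathcal A$ is a finite $\Sigma$-set, $\xi:\Omega\to\mathcal A$ is $\Sigma$-equivariant and $d$ is uniform in $\Omega$, put
$$
F(\xi)=\tfrac13\Ent(\xi_d,\xi_{dR},\xi_{dR^2})+\tfrac12\Ent(\xi_d,\xi_{d\iota})-\Ent(\xi_d).
$$
The following is the usual first moment bound, cf.\ \cite{Bow,BSz}.

\begin{lemma}\label{count}
Fix $\mathcal A$. With probability tending to one, for every real $f$ there are at most $e^{mf+\sqrt m}$ equivariant maps $\xi$ with $F(\xi)\le f$.
\end{lemma}

\begin{proof}
Regard the actions of $R$ and $\Sigma$ as fixed and that of $\iota$ as random. The laws $\mu_3,\mu_2,\mu_1$ of the triple, the pair and the single value in the definition of $F$ are $\Sigma$-invariant. There are $m^{O(1)}$ possibilities for them.

A map with triple law $\mu_3$ is determined by $m/3$ triples, and this sequence has probability $e^{-m\Ent(\mu_3)/3}$ under independent sampling from $\mu_3$. So there are at most $e^{m\Ent(\mu_3)/3}$ such maps. Likewise, for a given gluing, at most $e^{m\Ent(\mu_2)/2}$ maps have pair law $\mu_2$.

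The permutations of $\Omega$ that commute with $\Sigma$ preserve the law of the gluing. They act transitively on the maps with law $\mu_1$, of which there are at least $m^{-O(1)}e^{m\Ent(\mu_1)}$. Hence a given map has pair law $\mu_2$ with probability at most $m^{O(1)}e^{m\Ent(\mu_2)/2-m\Ent(\mu_1)}$. Now apply Markov's inequality for each choice of the three laws.
\end{proof}

Call a sequence of surfaces with $m\to\infty$ \emph{good} if they are connected and
\begin{itemize}
\item[(G1)] each $\gamma\ne1$ fixes $o(m)$ elements of $\Omega/\Sigma$;
\item[(G2)] the spectral gap of $M_0^O$ is bounded below;
\item[(G3)] the systole of $M$ is bounded below;
\item[(G4)] for each $\mathcal A$, the bound of Lemma \ref{count} holds for all large $m$.
\end{itemize}
There are events of probability tending to one such that every sequence drawn from them is good. Indeed, (G1) says that a random cubic graph has few short cycles. It is shown in \cite{BM} that, with probability tending to one, $M_0^O$ has Cheeger constant bounded below and has disjoint embedded cusp neighborhoods with boundary length at least any fixed $L$. The last property passes to $M^O$. For large $L$ it implies that the systole of $M$ is at least half that of $M^O$ \cite{Br,BM}, and the latter is bounded below because $M^O$ covers $\Gamma\backslash\HH$.

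From now on we fix a good sequence, a character $\chi$, and eigenfunctions $\psi=\psi_m$ of character $\chi$ whose eigenvalues converge to $\lambda=\frac14+s^2$, $s>0$.

\begin{lemma}\label{tight}
After multiplying the $\psi_m$ by constants and passing to a subsequence, $\psi_m\circ p_d$ with uniform $d$ converges in law in $C^\infty(\HH)$ to a random $\lambda$-eigenfunction $X$. The law of $X$ is $\Gamma$-invariant, $\mathbb P(X\ne0)>0$, and for some $\beta\in(0,1)$
\be\label{growth}
\E\sup_{B(i,\varrho)}|X|^\beta\le Ce^{\varrho}\qquad(\varrho\ge1).
\ee
Moreover $\psi_m^*$ converges in law to $X\circ g$, where $g\in G$ is random and independent of $X$.
\end{lemma}

\begin{proof}
In this proof $\lambda$ also denotes the eigenvalue of $\psi$. We recall Dong's computation \cite{Do}. Let $w=|\nabla\psi|^2+\frac\lambda2\psi^2$ and let $Q$ be the traceless Hessian of $\psi$. Then $\nabla w=2Q\nabla\psi$, and Bochner's formula gives
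$$
|\nabla w|^2=2|Q|^2|\nabla\psi|^2,\qquad \Delta w=2|Q|^2-(\lambda+2)|\nabla\psi|^2 .
$$
Hence $\Delta\log(w+\kappa)\ge-(\lambda+2)$ for every $\kappa>0$. Multiply by $(w+\kappa)^{\beta/2}$, integrate, and let $\kappa\to0$. For $v=w^{\beta/4}$ we get
$$
\int_M|\nabla v|^2\le\frac{\beta(\lambda+2)}8\int_Mv^2 .
$$
The function $v$ is $\Sigma$-invariant, the Dirichlet integral is conformally invariant, and the metric of $M$ is smaller than that of $M^O$ by the Schwarz--Pick lemma. Thus (G2) gives $\inf_c\int_M(v-c)^2\le C\int_M|\nabla v|^2$. Normalize $\psi$ so that $v^2$ has mean $1$. If $\beta$ is small, it follows that $v$ has mean at least $\frac12$. Also $\Delta v\ge-Cv$, so by the mean value inequality $\sup_{B(x,\varrho)}v^2$ has mean at most $Ce^\varrho$ over $x\in M$.

Write $p_d=P_d\circ f_d$, where $P_d:\HH\to M$ is a universal covering and $f_d:\HH\to\HH$ is holomorphic with $f_d(i)=i$, $f_d'(i)>0$. By (G1) there are $o(m)$ cusps, so $|M|/|M^O|\to1$ by Gauss--Bonnet. Let $z$ be uniform in a fundamental domain of $\Gamma$. The hyperbolic Jacobian of $f_d$ at $z$ is at most $1$ and has mean $|M|/|M^O|$. Therefore $p_d(z)$ is uniform on $M$ up to $o(1)$ in total variation. By normal families, $f_d\to{\rm id}$ locally uniformly in probability.

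The bounds on $v$ and elliptic estimates now give tightness, \eqref{growth}, and the assertion about $\psi_m^*$. Since $v$ is bounded in $L^2$, the lower bound on its mean survives in the limit.
\end{proof}

Let $\omega$ be a family of independent uniform variables indexed by the darts of $\HH$ and independent of $X$. The group $\Sigma$ acts on $(X,\omega)$ by multiplying $X$ by $\chi$. A \emph{label} is a $\Sigma$-equivariant measurable function $\xi_e$ of $(X,\omega)$. It takes values in a countable $\Sigma$-set, or in a Euclidean space on which $\Sigma$ acts by $\chi$. Its translates are denoted by $\xi_{\gamma e}$.

A finite or Euclidean label has a \emph{model}, that is, a sequence of equivariant maps $\xi^{(m)}$ on $\Omega$ such that $(\xi^{(m)}_{d\gamma})_\gamma$ converges in law to $(\xi_{\gamma e})_\gamma$. To construct one, sample $\omega$ on $\Omega/\Sigma$, approximate $\xi_e$ in probability by continuous functions, average them over $\Sigma$, and diagonalize. In the finite case, regard the values as basis vectors and round, using an extra symbol when no basis vector is close. Thus (G4) and truncation give
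\be\label{F}
\tfrac13\Ent(\xi_e,\xi_{Re},\xi_{R^2e})+\tfrac12\Ent(\xi_e,\xi_{\bar e})-\Ent(\xi_e)\ge0
\ee
for all labels of finite entropy. For a $\Gamma$-invariant label the left side is $-\frac16\Ent(\xi_e)$. Hence $X$ is ergodic.

\medskip
We pass to boundary values. Put $\tau=1+2is$ and $\check g(x)=|x|^{-\tau}g(1/x)$. The principal series representation
$$
\pi(\gamma^{-1})g(x)=|\gamma'(x)|^{\tau/2}g(\gamma x)
$$
of $G$ on $L^2(\R)$ is unitary and irreducible. We regard $g$ as a section over the circle $\R\cup\{\infty\}$, smooth if $g$ and $\check g$ are smooth. Let $\|\cdot\|_k$ be the norm of the Sobolev space $H^k$ on this circle.

The vectors $P_z(x)=c\,({\rm Im}\,z/|x-z|^2)^{\tau/2}$, normalized in $L^2$, satisfy $\pi(\gamma)P_z=P_{\gamma z}$. An eigenfunction bounded by $e^{k\,{\rm dist}(i,z)}$ equals $T(P_z)$ for a unique distribution $T$, and $\|T\|_{-a}\le C$ with $a,C$ depending only on $k,\lambda$ \cite{BaS}. Taking $k>1/\beta$ in \eqref{growth}, we find an integer $a\ge1$ such that $X(z)=T(P_z)$ with
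\be\label{moment}
\E\|T\|_{-a}^\beta<\infty .
\ee
We fix an integer $p$, large in terms of $a$ and $\beta$. Constants may depend on $s,a,\beta,p$ and on \eqref{moment}.

The Fourier transform of $P_{x+iy}$ at $u$ is a constant multiple of $|u|^{is}y^{1/2}K_{is}(y|u|)e^{-ixu}$, and $K_{is}$ is real. So all $P_z$ are fixed by an antiunitary involution $Jg=c\,|{-i}\partial_x|^{2is}\bar g$. It commutes with $G$, hence preserves smoothness, and
$$
Jg(x)=c_s\int|x-x'|^{-\tau}\,\overline{g(x')}\,dx'\qquad(x\notin{\rm supp}\,g),\qquad c_s\ne0 .
$$
An eigenfunction is real exactly when $T(Jg)=\overline{T(g)}$ for all $g$, and we then call $T$ real. The boundary value of $\Psi=\Psi_\lambda$ is the standard Gaussian process on the real Hilbert space $\mathcal H=\{h:Jh=h\}$.

Let $g\in C_c^\infty(0,\infty)$ be such that $h=Jg$ vanishes to order $p$ at $0$ and $\infty$. Then $h_\pm=h1_{\pm x>0}\in H^p$, and for real $T\in H^{-a}$
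\be\label{period}
T(h_-)=\overline{T(g)}-T(h_+).
\ee
We call the real and imaginary parts of \eqref{period} \emph{periods}, by analogy with \cite{LZ}. Their merit is that they can be computed from either side of $e$.

\begin{lemma}\label{periods}
A real $T\in H^{-a}$ whose periods all vanish is zero. Consequently the periods generate the Borel $\sigma$-field of the space of such $T$.
\end{lemma}

\begin{proof}
Suppose that a distribution $S$ satisfies $S(g)=S(Jg)=0$ for all $g$ supported in some open arc. Then $S=0$. Indeed, we may assume that the arc contains $\infty$. Then $S(|\cdot-x'|^{-\tau})=0$ for large $x'$, and expansion in $1/x'$ shows that all moments of $S$ vanish.

Write $T$ as a sum of derivatives of order at most $a$ of $L^2$ functions, and cut these functions at $0$ and $\infty$. This gives $T=T_++T_-$, with supports in the closed half-lines, and $T(h_-)=T_-(h)$. Thus $T_-(Jg)=0$ whenever $g\in C_c^\infty(0,\infty)$ and finitely many derivatives of $Jg$ vanish at $0,\infty$. By linear algebra there is $S$ supported in $\{0,\infty\}$ such that $(T_--S)(Jg)=0$ for all $g\in C_c^\infty(0,\infty)$. By the first paragraph $T_-=S$, so $T$ vanishes on $(-\infty,0)$. Since $T$ is real, the first paragraph applies to $T$ on that arc, and $T=0$. The last assertion follows because countably many periods separate points.
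\end{proof}

We come to the first ingredient. Eigenfunctions are identified with their boundary values.

\begin{lemma}\label{structure}
We have $X=X_0+\sigma\Psi'$, where $\sigma\ge0$ is a constant, $X_0$ is a $\Gamma\times\Sigma$-equivariant function of $X$, and $\Psi'$ is a copy of $\Psi$ independent of $X_0$. For every $t>0$ and $\Psi$ independent of $X_0$, the wave $X_0$ is almost surely a function of $X_0+\sqrt t\,\Psi$.
\end{lemma}

\begin{proof}
We use the following variant of the theorem of Cowling and Steger \cite{CS}.

\medskip
\noindent{\bf Claim.} {\it If $\vartheta$ is a unitary representation of $\Gamma$, every bounded $\Gamma$-map $L:\pi\to\vartheta\otimes\pi$ has the form $h\mapsto v\otimes h$, with $v$ fixed by $\Gamma$.}
\medskip

Take $\Psi$ independent of $X$. Put $X_t=X+\sqrt t\,\Psi$ and $\rho(h)=\E[\Psi(h)\mid X_t]$ for $h\in\mathcal H$. Expand $\rho(h)$ in Wiener chaos with respect to $\Psi$. The $k$-th term defines a bounded $\Gamma$-map $\mathcal H\to L^2(X)\otimes\mathcal H^{\otimes k}$. For $k\ge2$ the space $L^2(X)\otimes\mathcal H^{\otimes(k-1)}$ has no fixed vectors, because its matrix coefficients vanish at infinity. By the Claim and ergodicity,
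$$
\rho=\rho_0(X)+\alpha\Psi
$$
with a constant $\alpha$. We have $\alpha\|h\|^2=\E\rho(h)\Psi(h)=\E\rho(h)^2$. This is positive for smooth $h\ne0$, since $\E[\Psi(h)\arctan X_t(h)]>0$. Set
$$
X_0=X-\frac{\sqrt t}\alpha\rho_0(X)=X_t-\frac{\sqrt t}\alpha\rho .
$$
This is an equivariant function of $X$, and also a function of $X_t$.

Let $Z=X_t-X_0$, let $h$ be smooth and let $f$ be bounded. The definition of $\rho$, followed by Gaussian integration by parts with $X$ fixed, gives
$$
\E\big[Z(h)e^{iuZ(h)}f(X_0)\big]=\frac{\sqrt t}\alpha\,\E\big[\Psi(h)e^{iuZ(h)}f(X_0)\big]=\frac{iut}\alpha\|h\|^2\,\E\big[e^{iuZ(h)}f(X_0)\big].
$$
So $Z$ is independent of $X_0$ and distributed as $\sqrt{t/\alpha}\,\Psi$. Dividing by the characteristic function of $\sqrt t\,\Psi$, we get $X-X_0=\sigma\Psi'$ with $\sigma^2=t/\alpha-t$.

If $t'<t$, then $X_0$ is also a function of $X_{t'}$, because $X_t$ can be obtained from $X_{t'}$ by adding independent noise. Hence $\E[\Psi\mid X_{t'}]=\sqrt{t'}(X_{t'}-X_0)/(\sigma^2+t')$, and the construction at $t'$ returns the same $X_0$. Thus $X_0$ does not depend on $t$. It can be recovered at arbitrarily large noise levels, and therefore at all of them.

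\medskip
\noindent{\bf Proof of the claim.}
Since $\Gamma$ has finite covolume, sending $h$ to the function $g\mapsto(1\otimes\pi(g))L\pi(g^{-1})h$ defines a bounded $G$-map $\pi\to({\rm Ind}_\Gamma^G\vartheta)\otimes\pi$. Split ${\rm Ind}\,\vartheta$ into its $G$-fixed part and the complement $\vartheta_0$. Schur's lemma deals with the fixed part.

By Moore's theorem, $\vartheta_0$ has no nonzero vector fixed by all translations. A unitary representation of the affine group $\mathbf B\subset G$ with this property embeds in a multiple of $L^2(\mathbf B)$. Now $\pi={\rm Ind}_{\mathbf B}^G\phi$ for a character $\phi$, so $\vartheta_0\otimes\pi={\rm Ind}_{\mathbf B}^G(\vartheta_0|_{\mathbf B}\otimes\phi)$ embeds in a multiple of $L^2(G)$. As $\pi$ is not square integrable, it has no nonzero $G$-map into this space.
\end{proof}

From here on $T$ denotes the boundary value of $X_0$. It satisfies \eqref{moment}, and its real-linear functionals are labels.

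We measure information as follows. A \emph{form} is an expression $q=|x(T)|^2$, where $x$ is a real-linear map into a Euclidean space, continuous on $H^{1-p}$. Observing $q$ at time $t$ means observing $Y=\sqrt t\,x(T)+Z$, where $Z$ is an independent standard Gaussian vector. Let $I(tq)$ be the mutual information of $T$ and $Y$. For a form $q'=|x'|^2\le Cq$ put
$$
\mse_t(q'\mid q)=\E\big|x'-\E[x'\mid Y]\big|^2\le C\,{\rm rank}(q)/t .
$$
If $q_1\le q_2$, the observation of $q_1$ can be simulated from that of $q_2$. Therefore $I(q_1)\le I(q_2)$, and $\mse_t(q'\mid q_1)-\mse_t(q'\mid q_2)$ is nonnegative and additive in $q'$, hence increasing in $q'$. If $\tilde x$ is a function of a discrete variable $\xi$, then
\be\label{Ibound}
I(q)\le\Ent(\xi)+\tfrac12\E|x-\tilde x|^2 .
\ee
Finally, we have the identity of \cite{GSV},
\be\label{immse}
I(t_0q)=\frac12\int_0^{t_0}\mse_t(q\mid q)\,dt .
\ee
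It is usually stated for finite variance. On an interval $[t_1,t_0]$ with $t_1>0$ it extends to our case by conditioning on $|x|\le L$ and letting $L\to\infty$, using \eqref{moment} and the bound on $\mse_t$. One then lets $t_1\to0$, using \eqref{small} below.

For $y\ge1$ and a distribution $S$ on the circle, let
$$
\|S\|_{(y)}^2=\sum_k(1+k^2/y)^{1-p}|\hat S(k)|^2 ,
$$
so that $\|S\|_{(1)}=\|S\|_{1-p}$.

\begin{lemma}\label{quant}
Suppose that $\|S\|_{-a}\le y^aL$, where $S$ and the integer $L\ge1$ are random. There is a discrete function $\xi$ of $(S,L)$, equivariant under $S\mapsto-S$, which determines $S$ up to an error $1/y$ in $\|\cdot\|_{(y)}$ and satisfies $\Ent(\xi)\le Cy^{3/4}\,\E L^{\beta/2}$. Moreover,
\be\label{small}
I(q)\le C\eta^{\beta/8}\qquad\text{if } q\le\eta\|T\|_{1-p}^2,\quad 0<\eta\le1 .
\ee
\end{lemma}

\begin{proof}
The frequencies $|k|>k_0$ contribute at most $CLy^{a+(p-1)/2}k_0^{a+1-p}$ to the norm. Since $p$ is large, this is below $1/(2y)$ for some $k_0\le Cy^{2/3}L^{\beta/4}$. Let $\xi$ record $L$ and the remaining coefficients, rounded to precision $c/(yk_0)$. Then $\Ent(\xi)\le\Ent(L)+C\,\E[k_0\log(2Ly)]$, which gives the first assertion.

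For \eqref{small}, take $S=T$, $y=1$, $L=1+\lfloor\|T\|_{-a}\rfloor$ and $\mathcal B=\{L>\eta^{-1/4}\}$. Record $\xi$ only on $\mathcal B$, and approximate $T$ by $0$ elsewhere. The entropy is at most
$$
\Ent(1_{\mathcal B})+C\,\E[1_{\mathcal B}L^{\beta/2}]\le C\,\mathbb P(\mathcal B)^{1/2}\le C\eta^{\beta/8},
$$
and the error term in \eqref{Ibound} is at most $\eta^{1/2}$.
\end{proof}

The second ingredient is the next lemma. Forms are translated by $q_{\gamma e}(T)=q_e(T\circ\pi(\gamma))$.

\begin{lemma}\label{entropy}
Let $q_e,r_e^0$ be forms, let $\delta>0$, and assume that
$$
q_e\le q_e^+:=(1+\delta)(q_{e'}+q_{e''})+r_e^0 .
$$
If a real-linear functional $\ell$ satisfies $\ell^2\le q_e$ and $\ell^2\le q_{\bar e}$, then
$$
\int_0^{t_0}\big[\mse_t(\ell^2\mid q_e+q_{\bar e})-\mse_t(\ell^2\mid q^+_e+q^+_{\bar e})\big]\,dt\le8\delta I(t_0q_e)+4I(t_0r^0_e).
$$
\end{lemma}

\begin{proof}
Put $r_e=\delta(q_{e'}+q_{e''})+r_e^0$, and write $q_e=|x_e|^2$, $r_e^0=|u_e^0|^2$. By hypothesis,
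$$
x_e=\sqrt{1+\delta}\,A_0(x_{e'},x_{e''})+B_0u_e^0,\qquad A_0A_0^*+B_0B_0^*\le1 .
$$
Let $A=A_0/\sqrt{1+\delta}$ and $u_e=(\sqrt\delta\,x_{e'},\sqrt\delta\,x_{e''},u_e^0,0)$. Let $B=(\sqrt\delta A,B_0,B_1)$, with a suitable block $B_1$ acting on the zero coordinates. Then
$$
x_e=A(x_{e'},x_{e''})+Bu_e,\qquad|u_e|^2=r_e,\qquad AA^*+BB^*=1,\qquad\|A\|<1 .
$$
Take independent standard Gaussian vectors $W$ on the darts, and solve $Z_e=A(Z_{e'},Z_{e''})+BW_e$ by iteration. Each $Z_e$ is standard, and depends only on the values of $W$ at $e$ and its descendants. Define
$$
Y_e=\sqrt t\,x_e+Z_e,\qquad U_e=\sqrt t\,u_e+W_e,\qquad\text{so that}\quad Y_e=A(Y_{e'},Y_{e''})+BU_e .
$$
Let $U_e^\perp,W_e^\perp$ be the projections on $\ker B$. We consider three collections of coordinates:
\begin{itemize}
\item $\mathbf E=(Y_e,Y_{\bar e})$;
\item $\mathbf C$, the union of the translates of $(Y_e,Y_{\bar e},U^\perp_{\bar e})$ by $1,R,R^2$;
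\item $\mathbf D=\mathbf C\cup\iota\mathbf C$.
\end{itemize}
Write $\mathsf h$ for differential entropy, and let $\mathsf h_0=\mathsf h(BW_e)+\mathsf h(W_e^\perp)$.

\medskip
\noindent{\bf Claim.}
\be\label{hineq}
\mathsf h_0\le\tfrac13\mathsf h(\mathbf C)-\tfrac12\mathsf h(\mathbf E),\qquad \mathsf h_0\le\tfrac12\mathsf h(\mathbf D)-\tfrac23\mathsf h(\mathbf C).
\ee

A triangular change of variables takes $\mathbf C$ to the three rotates of $(Y_e,U_{\bar e})$. Another takes $\mathbf D$ to $Y_{Re},Y_{R^2e},Y_{e'},Y_{e''}$ and six variables $U$. In both cases the noises become independent. So $\mathbf E,\mathbf C,\mathbf D$ are the observations of the forms
$$
\mathcal E=q_e+q_{\bar e},\qquad\mathcal C=\sum_{j=0}^2(q_{R^je}+r_{R^j\bar e}),\qquad\mathcal D=\mathcal C'+\iota\mathcal C',\quad\text{where }\mathcal C'=\mathcal C-q_e .
$$
Note that $\mathcal C'\ge q^+_{\bar e}\ge q_{\bar e}$. Hence $\mathcal E\le\mathcal C\le\mathcal D$ and $\mathcal D\ge q_e^++q_{\bar e}^+$.

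At $t=0$ the entropies of $\mathbf E,\mathbf C,\mathbf D$ are $2\mathsf h(Z_e)$, $3\mathsf h(Z_e)+3\mathsf h_0$ and $4\mathsf h(Z_e)+6\mathsf h_0$, so both parts of \eqref{hineq} are equalities. Subtracting them, we obtain
\be\label{Iineq}
I(t\mathcal C)\ge\tfrac32I(t\mathcal E),\qquad\tfrac32I(t\mathcal D)\ge2I(t\mathcal C).
\ee
By invariance under $R$ and $\iota$,
\begin{align*}
\mse_t(\mathcal C\mid\mathcal C)-\tfrac32\mse_t(\mathcal E\mid\mathcal E)&=3\big[\mse_t(r_{\bar e}\mid\mathcal C)+\mse_t(q_e\mid\mathcal C)-\mse_t(q_e\mid\mathcal E)\big],\\
\tfrac32\mse_t(\mathcal D\mid\mathcal D)-2\mse_t(\mathcal C\mid\mathcal C)&=3\big[\mse_t(r_{\bar e}\mid\mathcal C)+\mse_t(\mathcal C'\mid\mathcal D)-\mse_t(\mathcal C'\mid\mathcal C)\big].
\end{align*}
Both sides have nonnegative integral over $[0,t_0]$, by \eqref{immse} and \eqref{Iineq}. Since $\ell^2\le q_e$ and $\ell^2\le\mathcal C'$, it follows that
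$$
\int_0^{t_0}\big[\mse_t(\ell^2\mid\mathcal E)-\mse_t(\ell^2\mid\mathcal D)\big]\,dt\le2\int_0^{t_0}\mse_t(r_{\bar e}\mid\mathcal C)\,dt .
$$
The last integrand is at most $2\delta\mse_t(q_e\mid q_e)+\mse_t(r_e^0\mid r_e^0)$. Now \eqref{immse} gives the lemma.

\medskip
\noindent{\bf Proof of the claim.}
Let $k=\dim x_e$. Define operators on $\R^k$-valued functions of darts by $(\mathbf AZ)_e=A(Z_{e'},Z_{e''})$ and $\mathbf L=(BB^*)^{-1/2}(1-\mathbf A)$.

On $\ell^2(\Gamma)$, the convolution kernel of $\mathbf A^j$, $j\ge1$, has $\ell^2$ norm at most $\sqrt k\|A\|^j$. It is supported on nontrivial elements of length $O(j)$. By Haagerup's inequality \cite{Ha}, which holds for virtually free groups, $\|\mathbf A^j\|\le Cj^C\|A\|^j$. So $\mathbf A$ has spectral radius less than one, and its powers have trace zero. Thus $\mathbf L$ is invertible, and by multiplicativity of the Fuglede--Kadison determinant
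\be\label{det}
{\rm tr}\log(\mathbf L^*\mathbf L)=-\log\det(BB^*).
\ee
The field $Z$ has covariance $(\mathbf L^*\mathbf L)^{-1}$.

Now work in the $km$-dimensional space of equivariant maps $\Omega\to\R^k$. For $\kappa>0$, apply $(\mathbf L^*\mathbf L+\kappa)^{-1/2}$ to white noise, and adjoin an independent equivariant white noise $W^\perp$. Approximate $(\,\cdot+\kappa)^{-1/2}$ and $\log(\,\cdot+\kappa)$ uniformly by polynomials, and use (G1). This shows two things as $m\to\infty$. First, the empirical law of the noise, jointly with a fixed model of the label $(x_e,u_e)$, converges in probability to the product law, with $Z$ replaced by the field $Z^\kappa$ of covariance $(\mathbf L^*\mathbf L+\kappa)^{-1}$. Second, the entropy of the noise is $m(\mathsf h_\kappa+o(1))$. By \eqref{det}, $\mathsf h_\kappa\to\mathsf h_0$ as $\kappa\to0$.

Add the model signal to this noise to form variables $(Y_d,U_d^\perp)$, of dimension $k'$ per dart. Round each coordinate to the nearest point of $\epsilon\mathbb Z$. The resulting random map has entropy at least $m(\mathsf h_\kappa+k'\log\frac1\epsilon+o(1))$. Next clip each coordinate at $\pm L$. For fixed $\epsilon$ and $\kappa$, a coordinate loses a bounded amount of entropy. It loses $o(1)$ as $L\to\infty$ if its mean is at most $L/2$ in absolute value. Since the signal is tight, the total loss divided by $m$ tends to $0$ as $L\to\infty$.

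By (G4), a random equivariant map into a fixed finite set, for which $F\to f$ in probability, has entropy at most $m(f+o(1))$. We apply this twice to the discretized variables. First label each dart by $(Y_e,Y_{\bar e},U_{\bar e}^\perp)$. Then $f\le\frac13\Ent(\mathbf C)-\frac12\Ent(\mathbf E)$, by submodularity of entropy. Next label each dart by $\mathbf C$. Then $f=\frac12\Ent(\mathbf D)-\frac23\Ent(\mathbf C)$.

Let $L\to\infty$ and then $\epsilon\to0$. By \eqref{moment} the discrete entropies are finite, and equal the differential entropy plus $\dim\cdot\log\frac1\epsilon+o(1)$. In both cases the multiples of $\log\frac1\epsilon$ cancel, because
$$
\dim\mathbf E=2k,\qquad\dim\mathbf C=3k+3k',\qquad\dim\mathbf D=4k+6k'.
$$
This proves \eqref{hineq} with $Z^\kappa$ and $\mathsf h_\kappa$. Finally let $\kappa\to0$. The noise covariances on $\mathbf D$ converge to a nondegenerate limit, so the entropies converge, by monotonicity of $I$ and its continuity in $t$.
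\end{proof}

It remains to construct forms to which Lemma \ref{entropy} applies. Since $T$ cannot be restricted to an arc, we let neighboring arcs overlap slightly. Let $n$ be a large integer and $K\ge8n$ a power of $2$. Let $V_n$ be the space of $g\in H^p$ that vanish on $(-K,-1/K)$, with the norm
$$
\|g\|_{V_n}^2=\|g\|_0^2+\mathcal N_n(g)+\mathcal N_n(\check g)+\mathcal K(g)+\mathcal K(\check g).
$$
Here $\rho_n(x)=\min(x/\sqrt n,\sqrt x)$ and
$$
\mathcal N_n(g)=\int_1^\infty\rho_n^{2p}|g^{(p)}|^2,\qquad \mathcal K(g)=K^{-p}\sum_{j=0}^pK^{-2j}\int_{-2/K}^{2/K}|\check g^{(j)}|^2 .
$$
For fixed $n,K$ this norm is equivalent to $\|\cdot\|_p$. It decreases with $n$ and is invariant under $g\mapsto\check g$. The substitution $x\mapsto1/x$ gives, for some constants $c_j$ with $c_p=1$,
\be\label{invert}
\mathcal N_n(\check g)=\int_0^1\min(n^{-p},x^p)\Big|\sum_{j=0}^pc_jx^jg^{(j)}(x)\Big|^2dx .
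\ee
In particular $\|g\|_{V_n}\le C\|g\|_p$, uniformly in $n$ and $K$. For $z=x_0+iy$, write $S_z$ for the composition of a distribution $S$ with $\pi(x\mapsto x_0+yx)$. Then $\|S_{iy}\|_{-a}\le Cy^a\|S\|_{-a}$ for $y\ge1$.

\begin{lemma}\label{spaces}
{\rm(a)} Every $g\in V_{n+1}$ splits as $g'+g''+g_0$, with
$$
\|g'\|^2_{V_n(e')}+\|g''\|^2_{V_n(e'')}+cn^p\|g_0\|_p^2\le(1+C_n/K)\|g\|^2_{V_{n+1}},
$$
where $V_n(\gamma e)=\pi(\gamma)V_n$ with the transported norm.

{\rm(b)} There is a linear splitting $g=g^\flat+\sum_y(f_y+\pi(\iota)f'_y)$ of $g\in V_n$, over the powers of two $2n\le y\le K$, with the following bounds. If $\|g\|_{V_n}=1$, then $\|g^\flat\|_a\le Cn^{3a}$, $\|g^\flat\|_p\le C_n$, and for every distribution $S$
$$
|S(f_y)|+|S(f'_y)|\le C\|S_{x_0+iy}\|_{(y)}\qquad(|x_0|\le y).
$$

{\rm(c)} If $q\le\|T\|^2_{V_n^*}$, then $I(q)\le C_nK^{3/4}$.
\end{lemma}

\begin{proof}
(a) Put $\eta=n^{-p}$. Fix $\varphi\in C_c^\infty(\frac13,3)$ with $0\le\varphi\le1$, $\varphi(1/x)=\varphi(x)$ and $\varphi=1$ on $[\frac12,2]$. For a large constant $\Lambda$, set $g_0=\Lambda\eta\varphi g$ and $f=g-g_0$.

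Take a smooth $\Theta:\R\to[0,1]$ with $\Theta(u)+\Theta(-u)=1$ and $\Theta=1$ on $[\frac14,\infty)$. Let $\theta(x)=\Theta(K\log x)$ for $x>0$, $\theta=1$ on $[-\infty,-K]$, and $\theta=0$ on $[-1/K,0]$. Set $g'=\theta f$ and $g''=(1-\theta)f$. The norms to be estimated are the $V_n$-norms of $f_1(x)=(\theta f)(x+1)$ and of $(\theta\check f)(x+1)$. By symmetry it is enough to treat $f_1$. Put
$$
D_0=\int_{1/2}^2|g|^2,\qquad D_1=\int_1^3\big(|g^{(p)}|^2+|\check g^{(p)}|^2\big).
$$
By interpolation, for every $\kappa>0$,
\be\label{interp}
\|g\|^2_{H^p(1/3,3)}\le C(D_0+D_1),\qquad\|g\|^2_{H^{p-1}(1/2,2)}\le\kappa D_1+C_\kappa D_0 .
\ee

If $\Lambda\eta\le1$, the $L^2$ terms satisfy $\|g'\|_0^2+\|g''\|_0^2\le\|g\|_0^2-\Lambda\eta D_0$.

Near $u=0$ we have $\check f_1(u)=|1+u|^{-\tau}\check g(u/(1+u))$, and $\check g$ vanishes on $(-K,-1/K)$. Hence $\mathcal K(f_1)\le(1+C/K)\mathcal K(g)$. The term $\mathcal K(\check f_1)$, and the part $x\le1/K$ of \eqref{invert} for $\mathcal N_n(\check f_1)$, are at most $CK^{-p}\|f\|^2_{H^p(1/2,2)}\le C_nK^{-p}\|g\|^2_{V_{n+1}}$.

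The rest of $\mathcal N_n(\check f_1)+\mathcal N_n(f_1)$ is at most
$$
2\eta\int_1^2(x-1)^{2p}|f^{(p)}|^2+C\eta\|f\|^2_{H^{p-1}(1,2)}+\int_2^\infty\rho_n(x-1)^{2p}|f^{(p)}|^2 .
$$
We have $\rho_n(x-1)\le\rho_{n+1}(x)$. This is clear for $x\ge n+1$, and otherwise follows from $x-1\le xn/(n+1)$. On $[1,3]$ the weights multiplying $|f^{(p)}|^2$ are even below $\frac12\rho_{n+1}(x)^{2p}$. Replacing $f$ by $g$ costs at most $C\Lambda\eta^2(D_0+D_1)$.

Altogether, $\|g'\|^2_{V_n(e')}+\|g''\|^2_{V_n(e'')}-(1+C_n/K)\|g\|^2_{V_{n+1}}$ is at most
$$
\eta\big[-\Lambda D_0-cD_1+C\|g\|^2_{H^{p-1}(1/2,2)}+C\Lambda\eta(D_0+D_1)\big].
$$
In \eqref{interp} take $\kappa$ small, then take $\Lambda$ large, and then $n$ large. The last expression is then at most $-c\eta(D_0+D_1)\le-c'\eta^{-1}\|g_0\|_p^2$.

(b) Use a dyadic partition of unity on the circle. The piece $g^\flat$ is supported in $[\frac1{4n},4n]$. For $y<K$ the piece $f_y$ is supported in $[y/2,2y]$, and $f_K$ is supported in $|x|\ge K/2$. The pieces near $0$ are defined symmetrically.

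Since $\rho_n\ge n^{-1/2}$, interpolation gives $\|g^{(j)}\|_{L^2(1,4n)}\le Cn^{j/2}$ for $j\le p$, and the same holds for $\check g$. Passing to the circle costs a factor $Cn^2$ per derivative, whence the bounds on $g^\flat$.

Since $\rho_n(x)=\sqrt x$ for $x\ge n$, the function $h(x)=y^{\tau/2}f_y(yx)$ satisfies $\|h\|_0+y^{-p/2}\|h\|_p\le C$. For $y=K$ this follows from the term $\mathcal K(g)$. The bound persists under translation by $x_0/y$, and it gives $\sum_k(1+k^2/y)^p|\hat h(k)|^2\le C$. The estimate follows by Cauchy--Schwarz.

(c) Apply Lemma \ref{quant} to $T$ at scale $1$, and to $T_{iy}$ and $(T\circ\pi(\iota))_{iy}$ at each scale $y$ in (b). The total entropy is $O(K^{3/4})$. By (b), these data determine $T$ up to an error $C_n$ in $V_n^*$. Now use \eqref{Ibound}.
\end{proof}

\section{Proof of the Proposition}

We keep the notation of Section 2. The first two steps show that $X_0$ is deterministic.

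\medskip
\noindent{\bf Step 1. A very noisy observation determines the periods.}

Fix finitely many periods $\ell$. Let $n$ be large and $t_0=n^{-7a}$. We shall choose $n_1>n$, and then $K\ge8n_1$. For $n\le k\le n_1$, let $q_e^k$ be the squared norm of the restriction of $T$ to a finite-dimensional subspace $F_k\subset V_k$, and let $\mathcal E^k=q_e^k+q_{\bar e}^k$.

We include in $F_k$ the functions $g,h_+,\pi(\iota)h_-$ occurring in \eqref{period}. After multiplying each $\ell$ by a fixed constant, we then have $\ell^2\le q_e^k$ and $\ell^2\le q_{\bar e}^k$ for all $k$ and $K$. By compactness of $H^p\subset H^{p-1}$, we may take $F_k$ so large that
$$
\|T\|^2_{V_k^*}\le q_e^k+k^{-p}\|T\|^2_{1-p}.
$$
By Lemma \ref{spaces}(a) and Cauchy--Schwarz, both $q_e^k$ and $q_e^{k+1}$ are at most
$$
\|T\|^2_{V_{k+1}^*}\le(1+\delta_k)(q^k_{e'}+q^k_{e''})+Ck^{-p}\|T\|^2_{1-p},\qquad\delta_k=C_k/K\le1 .
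$$
These two forms have finite rank, so in their bounds the last term may be replaced by a single finite-rank form $r_e^0$ below it. Indeed, the linear maps defining them factor through contractions of finite rank, and these involve only a finite-dimensional projection of $T\in H^{1-p}$.

Thus Lemma \ref{entropy} applies to $q^k$, with $q^+\ge q^{k+1}$. Its integrand is nonnegative, so by Lemma \ref{spaces}(c) and \eqref{small},
$$
\int_{t_0/2}^{t_0}\big[\mse_t(\ell^2\mid\mathcal E^k)-\mse_t(\ell^2\mid\mathcal E^{k+1})\big]\,dt\le C_kK^{-1/4}+Ck^{-p\beta/8}.
$$
Summing over $n\le k<n_1$ and using monotonicity in $t$, we obtain
\be\label{telescope}
\mse_{t_0}(\ell^2\mid\mathcal E^n)\le\mse_{t_0/2}(\ell^2\mid\mathcal E^{n_1})+C_{n_1}K^{-1/4}+Cn^{7a+1-p\beta/8}.
\ee
The last term tends to $0$ with $1/n$, since $p$ is large.

Let $h_1,h_2,\ldots$ be a trigonometric orthonormal basis of $\mathcal H$. By Lemma \ref{structure}, noisy observations of all the $T(h_j)$ determine $T$. By martingale convergence there is $j_1=j_1(n)$ with
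$$
\mse_{t_0/2}\Big(\ell^2\ \Big|\ \ell^2+\tfrac14\sum_{j\le j_1}T(h_j)^2\Big)\le\frac1n .
$$
Split each $h$ in the span of $h_1,\ldots,h_{j_1}$ into a part in $V_{n_1}(e)$ and a part in $V_{n_1}(\bar e)$, using a cutoff at scale $1/K$ near $0$ and $\infty$. By \eqref{invert}, the squared norms of the two parts add up to at most
$$
\|h\|_0^2+C(n_1^{-p}+K^{-p})\|h\|_p^2\le2\|h\|_0^2,
$$
provided $n_1$ is large. Include the first parts, and the $\iota$-translates of the second parts, in $F_{n_1}$. Then $\mathcal E^{n_1}\ge\frac12\sum_{j\le j_1}T(h_j)^2$. Since also $\mathcal E^{n_1}\ge2\ell^2$, the first term on the right of \eqref{telescope} is at most $1/n$. Finally we choose $K=K(n)$ large, and conclude that
\be\label{determined}
\mse_{t_0}(\ell^2\mid\mathcal E^n)\to0\qquad(n\to\infty).
\ee

\medskip
\noindent{\bf Step 2. This observation sees only the two cusps of $e$.}

For each power of two $2n\le y\le K$, use $\omega$ to mark darts equivariantly, in such a way that among the darts ending at a given cusp, consecutive marks are between $y$ and $2y$ steps apart. A greedy choice of a maximal $y$-separated set does this. The darts ending at $\infty$ start at the integers. Let $x_y$ be the marked integer nearest to $0$, the larger one in case of a tie. Then $|x_y|\le y$.

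Let the label $\xi_e$ record, for each $y$, the number $x_y$ and the quantization of $T_{x_y+iy}$ given by Lemma \ref{quant}, with $L=1+\lfloor C\|T_{x_y+i}\|_{-a}\rfloor$. When we pass from $e$ to $e'$, the nearest mark at scale $y$ changes with probability at most $1/y$. If it does not change, the old data at that scale determine the new data. Since $\omega$ is independent of $T$,
\be\label{slow}
\Ent(\xi_e\mid\xi_{e'})=\Ent(\xi_{e'}\mid\xi_e)\le C\sum_yy^{-1}y^{3/4}\le Cn^{-1/4}.
\ee

By Lemma \ref{spaces}(b), the pair $(\xi_e,\xi_{\bar e})$ determines the restrictions of $T$ to $V_n(e)$ and $V_n(\bar e)$ up to an error $Cn^{3a}\|T\|_{-a}+C$. Multiplied by $\sqrt{t_0}$, this tends to $0$ in probability. Replace the signal in the observation of $\mathcal E^n$ by this approximation. The joint law of $T$ and the observation changes by $o(1)$ in total variation. Using \eqref{determined} and fixing a suitable value of the noise, we see that each $\ell$ is within $o(1)$ in probability of a function of $(\xi_e,\xi_{\bar e})$.

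Write $\xi_j=\xi_{R^je}$ for $j=0,1,2$. Since $\bar e'=Re$, \eqref{slow} lets us replace $\xi_{\bar e}$ by $\xi_1$. Let $\phi$ be any bounded measurable function of $X_0$, and let $\kappa>0$. By Lemma \ref{periods}, $\phi$ and its two rotates can be approximated in $L^2$ by bounded continuous functions of finitely many periods. Carry out the construction for these periods, and rotate back. For large $n$, we find that $\phi$ is within $\kappa$ in $L^2$ of a function of \emph{any two} of $\xi_0,\xi_1,\xi_2$. These functions may be taken bounded by $\sup|\phi|$.

On the other hand, apply \eqref{F} to the label $(\xi_e,\xi_{\bar e})$ and use \eqref{slow}. In terms of mutual informations, this gives
$$
I(\xi_0;\xi_1\mid\xi_2)+I(\xi_2;\xi_0,\xi_1)=3\Ent(\xi_0,\xi_1)-2\Ent(\xi_0,\xi_1,\xi_2)\le Cn^{-1/4}.
$$
By cyclic symmetry and Pinsker's inequality, the law of $(\xi_0,\xi_1,\xi_2)$ is within $o(1)$ in total variation of the product of its marginals. Under the product law our three functions are therefore within $3\kappa$ of one another, and each omits a different variable. So averaging the first function over any one variable moves it by at most $3\kappa$, and it is within $9\kappa$ of a constant. Hence $\phi$ is within $11\kappa$ of a constant.

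Since $\phi$ and $\kappa$ were arbitrary, $X_0$ is deterministic.

\medskip
\noindent{\bf Step 3. Proof of (i).}

If $\chi\ne1$, then $X_0$ and $-X_0$ have the same law, so $X_0=0$. Thus $X=\sigma\Psi'$, and $\sigma>0$ by Lemma \ref{tight}. The law of $\Psi_\lambda$ is $G$-invariant, so $\psi_m^*/\sigma\to\Psi_\lambda$ in law.

We have shown this along a subsequence of any sequence of new eigenfunctions, with eigenvalues in $[\lambda_-,\lambda_+]$, on any good sequence of surfaces. Since the law of $\Psi_\lambda$ is continuous in $\lambda$, (i) follows.

\medskip
\noindent{\bf Step 4. Counting nodal domains.}

If $D_x$ is the nodal domain of $\psi$ containing $x$, then
\be\label{average}
\frac N{|M|}=\frac1{|M|}\int_M\frac{dx}{|D_x|}.
\ee
By (G3) the surfaces have uniformly bounded geometry. So the Faber--Krahn inequality for small domains gives $|D_x|\ge c(\lambda_+)>0$, as in Pleijel's argument. By (G1) and the proof of Lemma \ref{tight}, the injectivity radius at a uniform point tends to infinity in probability. It therefore suffices to show that $1/|D|$ is almost surely continuous at $\Psi_\lambda$ under local $C^1$ convergence.

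Almost surely $\Psi_\lambda$ does not vanish at the base point, and $0$ is a regular value by Bulinskaya's lemma. Continuity is then clear if $D$ is bounded or has infinite area. It remains to exclude unbounded domains of finite area.

The number of nodal domains meeting a unit disc has finite mean. Indeed, those contained in the disc are controlled by the Faber--Krahn inequality, and the others by the Kac--Rice formula for the zeros on its boundary. Let each point $x$ send mass with density $1/|D_x|$ to the $1$-neighborhood of $D_x$. The mass received at a point is at most the number just bounded. By the mass transport principle \cite{BeS}, the mass sent is almost surely finite. It would be infinite if $D_x$ were unbounded and of finite area.

Hence \eqref{average} converges to $\nu(\lambda)$ along the subsequences of Step 3. The same continuity shows that $\nu$ is continuous in $\lambda$. This proves the first inequality in (ii).

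The spherical function has a bounded nodal domain around its center, with regular boundary, and it lies in the support of the law of $\Psi_\lambda$. So $\nu(\lambda)>0$. When lengths are multiplied by $\sqrt\lambda\to\infty$, the spherical function converges smoothly to $J_0$, and $\Psi_\lambda$ converges in law to the Gaussian plane wave. The continuity argument applies to that wave as well, and the rescaled areas are bounded below by the Faber--Krahn inequality. Hence $\nu(\lambda)/\lambda$ tends to the mean of $1/|D|$ for the plane wave, which is $\nu_0$. Since $\mu(\lambda)\sim\lambda/4\pi$, we get $\nu(\lambda)/\mu(\lambda)\to c_0$.

Finally, the heat trace on the functions of character $\chi$ is
$$
2^{-b}\sum_{\theta\in\Sigma}\chi(\theta)\int_Me^{t\Delta}(x,\theta x)\,dx .
$$
For uniform $x$, the injectivity radius and the distances from $x$ to $\theta x$, $\theta\ne1$, tend to infinity in probability. Together with (G3), this shows that the trace divided by $|M|$ converges to $2^{-b}$ times the diagonal value of the heat kernel of $\HH$. That value is $\int e^{-tu}\,d\mu(u)$. So each character contributes $(2^{-b}\mu(\lambda)+o(1))|M|$ eigenvalues up to $\lambda$, uniformly on $[\lambda_-,\lambda_+]$. This gives the proportion of new eigenfunctions and the second inequality in (ii). The Proposition is proved. \hfill$\square$

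\medskip
\noindent{\bf Remark.}
The assumption $\chi\ne1$ was used only in Step 3. For the trivial character, and in particular for all eigenfunctions with eigenvalue in $[\lambda_-,\lambda_+]$ on the Brooks--Makover surfaces themselves ($b=0$), the argument shows that every local limit in Lemma \ref{tight} is $X_0+\sigma\Psi_\lambda$. Here $X_0$ is a deterministic $PSL_2(\mathbb Z)$-invariant eigenfunction of moderate growth. We have not excluded that $X_0$ is an Eisenstein series or a cusp form, which is why the Proposition is stated for new eigenfunctions.

\end{document}
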